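\documentclass[11pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}

\title{Extreme Gaps in the Long-Range Riesz Gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $N$ particles on a circle with pair potential $|x|^{-s}$, $0<s<1$, at an arbitrary inverse temperature $\beta>0$. We prove that the largest and the smallest gaps between neighbouring particles converge, after rescaling, to two independent Poisson processes. In particular, both extremes have Gumbel fluctuations. We also prove the analogue of Dyson's large gap formula: a gap exceeds $r$ mean spacings with probability $\exp(-(\beta c_s+o(1))r^{2-s})$, where $c_s$ is explicit.
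\end{abstract}

\subjclass[2020]{60G70, 60G55, 82B21}
\keywords{Riesz gas, extreme gaps, gap probabilities, Poisson approximation, log-concave measures}

\maketitle

\section{Introduction}

Dyson \cite{Dyson} described the eigenvalues of a random unitary matrix as a gas of particles on the circle with logarithmic repulsion. Replacing the logarithm by $|x|^{-s}$ gives the \textit{Riesz gas}. For $0<s<1$ the potential is not integrable at infinity, and the gas is called \textit{long-range}. We refer to \cite{Lewin} for a survey.

For the logarithmic gas, the extreme gaps between neighbouring particles have received much attention. At $\beta=2$ the smallest gaps were shown to be asymptotically Poisson by Vinson \cite{Vinson} and by Ben Arous and Bourgade \cite{BAB}, who also found the size of the largest gaps. Feng and Wei obtained the Gumbel law for the largest gap at $\beta=2$ in \cite{FWlarge}, and treated the smallest gaps for integer $\beta$ in \cite{FWsmall}. These results use exact formulas. A Poisson law for the largest gaps at general $\beta$ is formulated as Conjecture~6.1 in \cite{CbetaE}. The size of the largest gap is governed by Dyson's prediction that a gap of $r$ mean spacings has probability $\exp(-(\beta\pi^2/16+o(1))r^2)$, which Valk\'o and Vir\'ag \cite{VV} proved in a refined form for all $\beta$ by means of a diffusion representation. Outside random matrix theory, Feng and Muirhead \cite{FM} recently proved a Poisson law for the largest gaps between the zeros of stationary Gaussian processes.

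For the Riesz gas neither a matrix model nor a formula for the correlation functions is known. Its typical local behaviour is nevertheless well understood. Lebl\'e and Serfaty \cite{LS} proved a large deviation principle for the empirical field, and Dereudre and Vasseur \cite{DV} studied the infinite volume Gibbs states. Closest to the present paper is the work of Boursier \cite{Bou1,Bou2}. He showed that a sum of $k$ consecutive gaps fluctuates on the scale $k^{s/2}$, proved that correlations between gaps decay polynomially, and constructed the thermodynamic limit. To our knowledge, the limit laws of the extreme gaps have not been determined for any $s\in(0,1)$ and $\beta>0$. They depend on events of probability $1/N$, whose joint probabilities have to be controlled with a small relative error.

Our Main Theorem determines these laws for all $s\in(0,1)$ and $\beta>0$. Let $y_0,\ldots,y_{N-1}$ be the gaps, in units of the mean spacing. The theorem implies that
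\begin{equation}\label{gumbel}
\mathbb P\left(\max_i y_i\le r_N\Big(1+\frac{u}{(2-s)\log N}\Big),\ \min_i y_i\ge t_N\Big(1-\frac{v}{s\log N}\Big)\right)\longrightarrow e^{-e^{-u}-e^{-v}}
\end{equation}
for all $u,v\in\R$. Here $r_N$ and $t_N$ are quantiles of a single gap, and
\begin{equation}\label{def_c}
r_N\sim\Big(\frac{\log N}{\beta c_s}\Big)^{\frac1{2-s}},\qquad
t_N\sim\Big(\frac{\beta}{\log N}\Big)^{\frac1s},\qquad
c_s\coloneqq\frac{\sin(\frac{\pi s}2)\,\Gamma(\frac{3-s}2)^2}{(1-s)\,\Gamma(3-s)}.
\end{equation}
As $s\to0$ we have $|x|^{-s}\approx1-s\log|x|$ and $c_s/s\to\pi^2/16$, in agreement with Dyson's formula.

The proof has two parts. First we estimate the probabilities of one and of two extreme gaps. The largest gap has only polylogarithmic length, so errors of order $N$ in the energy cannot be tolerated. We apply the Pr\'ekopa--Leindler inequality, in the manner of Maurey \cite{Maurey} and Bobkov and Ledoux \cite{BL}. Its deficit is a sum of non-negative terms, and we localise by discarding most of them. This shows that two given gaps are both extreme with probability at most $N^{-2+o(1)}$.

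The second part is a covariance bound for functions of macroscopically many gaps, in terms of the Euclidean norms of their gradients. As in \cite{Bou2}, we use the Helffer--Sj\"ostrand formula in the gap variables and compare the Hessian of the energy with a constant matrix. The modification of the energy outside a set of high probability follows \cite{BEY,Bou1,Bou2}. The bound that we need then comes from a commutator identity.

Section~\ref{sec:setting} introduces the model. Section~\ref{sec:main} contains the Main Theorem and the consequences of convexity that are used throughout. The tails of the gap distribution are determined in Section~\ref{sec:tails}, and the covariance bound is proved in Section~\ref{sec:estimate}. The Poisson limit is deduced in Section~\ref{sec:completing}.

\section{The Riesz Gas and its Gaps}\label{sec:setting}

Fix $0<s<1$ and $\beta>0$, and set $g(x)\coloneqq|x|^{-s}$. The periodic Riesz potential on $\R/N\Z$ is given in terms of the Hurwitz zeta function by
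\[
g_N(x)\coloneqq N^{-s}\big(\zeta(s,x/N)+\zeta(s,1-x/N)\big),\qquad 0<x<N.
\]
We only use that it is even and that $g_N'(x)=\sum_{m\in\Z}g'(x+mN)$. The \textit{circular Riesz gas} is the probability measure
\[
\frac1{Z_{N}}\exp\Big(-\beta\sum_{i<j}g_N(\xi_i-\xi_j)\Big)\,d\xi_1\cdots d\xi_N\qquad\text{on }(\R/N\Z)^N .
\]
We lift the configuration to $\R$ and label it increasingly as $(x_i)_{i\in\Z}$, with $x_0\in[0,N)$ representing $\xi_1$. Thus $x_{i+N}=x_i+N$. The gaps and their partial sums are
\[
y_i\coloneqq x_{i+1}-x_i,\qquad S_{i,k}(y)\coloneqq y_i+\ldots+y_{i+k-1},\qquad i\in\Z_N\coloneqq\Z/N\Z,\quad k\ge1 .
\]
The point $x_0$ is uniformly distributed and independent of $y$. Let $\mu$ be the law of $y$. It is carried by the positive vectors in the hyperplane $\Pi\coloneqq\{y\in\R^{\Z_N}:\sum_iy_i=N\}$ and is invariant under cyclic shifts. In particular $\E y_0=1$.

For $a,k>0$ we set
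\[
b(a,k)\coloneqq g(a)-g(k)-g'(k)(a-k).
\]
This function is convex in $a$, and
\begin{equation}\label{b_lower}
b(a,k)=k^{-s}\,b(a/k,1),\qquad b(a,1)\ge c\min(|a-1|,|a-1|^2).
\end{equation}

\begin{lemma}\label{lem:H}
The measure $\mu$ has a density proportional to $e^{-\beta H}$, where
\[
H(y)\coloneqq\sum_{i\in\Z_N}\sum_{k\ge1}b\big(S_{i,k}(y),k\big).
\]
\end{lemma}

\begin{proof}
Since $S_{i,k}(y)-k$ is $N$-periodic in $k$, the series converges locally uniformly with its derivatives. For $\sum_iv_i=0$ we have
\begin{equation}\label{hessian}
\nabla^2H(y)[v,v]=\sum_{i\in\Z_N}\sum_{k\ge1}g''(S_{i,k}(y))\,S_{i,k}(v)^2 .
\end{equation}
Grouping the terms according to the pair $\{i,i+k\}\subset\Z_N$ shows that this is also the Hessian of $\sum_{0\le i<j<N}g_N(x_j-x_i)$. The difference of the two functions is affine and shift invariant on $\Pi$, hence constant.
\end{proof}

\begin{remark}
The letters $c,C$ stand for positive constants that may change from one occurrence to the next. They may depend on $s$, $\beta$ and on auxiliary functions that have been fixed, but never on $N$. We always assume that $N$ is sufficiently large.
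\end{remark}

\begin{definition}
Define $r_N$ and $t_N$ by $\mu(y_0>r_N)=\mu(y_0<t_N)=1/N$, and set
\[
u^+(a)\coloneqq(2-s)\Big(\frac a{r_N}-1\Big)\log N,\qquad u^-(a)\coloneqq s\Big(1-\frac a{t_N}\Big)\log N .
\]
The processes of large and of small gaps are the random measures
\[
\chi_N^\pm\coloneqq\sum_{i=0}^{N-1}\delta_{(x_i/N,\;u^\pm(y_i))}\qquad\text{on }\ \R/\Z\times(-\infty,\infty].
\]
\end{definition}

\section{Convexity and the Main Theorem}\label{sec:main}

\begin{theorem}[Main Theorem]\label{MAIN}
Let $0<s<1$ and $\beta>0$, and let $c_s$ be as in \eqref{def_c}.
\begin{enumerate}
\item[(i)] If $N\to\infty$, $r\to\infty$ and $r/N\to0$, then
\[
\log\mu(y_0>r)=-(\beta c_s+o(1))\,r^{2-s}.
\]
\item[(ii)] As $N\to\infty$,
\[
\beta c_s\,r_N^{2-s}=(1+o(1))\log N,\qquad \beta\,t_N^{-s}=\log N-\frac{1+s}s\log\log N+\mathcal O(1).
\]
\item[(iii)] The pair $(\chi_N^+,\chi_N^-)$ converges in distribution, for the vague topology, to a pair of independent Poisson processes, each with intensity $d\vartheta\,e^{-u}du$.
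\end{enumerate}
\end{theorem}

\begin{remark}
\begin{enumerate}
\item[(a)] The sets $\R/\Z\times[u,\infty]$ are compact. Hence (iii) implies \eqref{gumbel}, and it gives the joint limit law of the $k$ largest and the $k$ smallest gaps and of their locations for every fixed $k$.
\item[(b)] A fixed arc of length $r$ is empty with probability $\int_r^\infty\mu(y_0>a)\,da$. The integrand is log-concave, so this probability satisfies (i) as well.
\item[(c)] The centring in (iii) is by exact quantiles. We do not expand $r_N$ and $t_N$ beyond (ii), which is not precise enough to replace them in the definition of $u^\pm$.
\end{enumerate}
\end{remark}

We will use the following classical facts.

\begin{enumerate}
\item[(F1)] (Pr\'ekopa--Leindler, see \cite{BrL}.) Let $0<\lambda<1$. If non-negative measurable functions on $\R^n$ satisfy $h(\lambda y+(1-\lambda)z)\ge f_1(y)^\lambda f_2(z)^{1-\lambda}$ for all $y,z$, then $\int h\ge(\int f_1)^\lambda(\int f_2)^{1-\lambda}$. In particular, marginals and tail functions of log-concave densities are log-concave.
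\item[(F2)] (\cite{Gru,Borell}.) A real random variable $Z$ with a log-concave density satisfies $\mathbb P(Z\ge\E Z)\ge1/e$ and $\mathbb P(|Z|>t\,\E|Z|)\le Ce^{-ct}$, with absolute constants.
\item[(F3)] (See \cite{BL}.) Suppose that a probability density $e^{-V}$ on a convex set satisfies $\nabla^2V\ge A$ for a constant positive definite matrix $A$. Then $\langle v,y\rangle$ deviates from its mean by more than $t$ with probability at most $2\exp(-t^2/(2\langle v,A^{-1}v\rangle))$.
\end{enumerate}

\begin{lemma}\label{lem:convex}
Let $V:\Pi\to[0,\infty]$ be convex with $V(\mathbf 1)=0$, where $\mathbf 1=(1,\ldots,1)$, and let $\pi$ be a probability measure with density proportional to $e^{-\beta V}$.
\begin{enumerate}
\item[(i)] We have $\int V\,d\pi\le N/\beta$.
\item[(ii)] For Borel sets $E,G\subset\{V<\infty\}$ with $\pi(G)>0$ and for $0<\lambda<1$,
\[
\log\pi(E)\le\frac1\lambda\log\frac1{\pi(G)}-\frac\beta\lambda\inf_{y\in E,\,z\in G}\Big(\lambda V(y)+(1-\lambda)V(z)-V(\lambda y+(1-\lambda)z)\Big).
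\]
\end{enumerate}
\end{lemma}

\begin{proof}
We have $V(\mathbf 1+\lambda(y-\mathbf 1))\le\lambda V(y)$. A change of variables gives $1\ge\lambda^{N-1}\int e^{\beta(1-\lambda)V}d\pi$. Jensen's inequality and $\lambda\to1$ prove (i). For (ii), let $m$ be the infimum and apply (F1) to $f_1=1_Ee^{-\beta V}$, $f_2=1_Ge^{-\beta V}$ and $h=e^{-\beta m-\beta V}$.
\end{proof}

For $V=H$, part (ii) reads
\begin{equation}\label{PL}
\log\mu(E)\le\frac1\lambda\log\frac1{\mu(G)}-\beta\inf_{y\in E,\,z\in G}\ \sum_{i\in\Z_N}\sum_{k\ge1}d_\lambda\big(S_{i,k}(y),S_{i,k}(z)\big),
\end{equation}
where
\[
d_\lambda(a,k)\coloneqq g(a)-g(k)-\frac{g(k+\lambda(a-k))-g(k)}\lambda .
\]
The function $d_\lambda$ is homogeneous of degree $-s$. By convexity it is non-negative and increases to $b$ as $\lambda\downarrow0$. This remains true for $a\in\{0,\infty\}$ if we set $b(0,k)=b(\infty,k)=\infty$. For $\lambda\le1/2$ we have
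\begin{equation}\label{d_small}
d_\lambda(a,k)\ge d_{1/2}(a,k)\ge g(a)-2g(k/2).
\end{equation}

Part (i) gives a law of large numbers that is uniform in $N$.

\begin{lemma}\label{lem:LLN}
We have $\E|S_{0,n}/n-1|\le Cn^{-(1-s)/4}$ for all $n\ge1$. Consequently, for fixed $R$,
\[
\sup_{|t|\le R}\Big|\frac{x_{\lfloor rt\rfloor}-x_0}r-t\Big|\to0\qquad\text{in probability as }r\to\infty,\text{ uniformly in }N.
\]
\end{lemma}

\begin{proof}
Lemma \ref{lem:convex}~(i) and shift invariance give $\sum_kk^{-s}\,\E\,b(S_{0,k}/k,1)\le1/\beta$. Hence there is $k\le\sqrt n$ with $\E\,b(S_{0,k}/k,1)\le Cn^{-(1-s)/2}$. By \eqref{b_lower}, $\E|S_{0,k}/k-1|\le Cn^{-(1-s)/4}$. Splitting $S_{0,n}$ into sums of length $k$ and a remainder of length less than $k$ proves the first claim. The second one follows because $x_i$ is increasing in $i$.
\end{proof}

\section{The Gap Distribution and its Tails}\label{sec:tails}

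We begin with small gaps, which are governed by the repulsion of a single pair.

\begin{lemma}\label{lem:small}
For $0<t\le1/4$ we have
\[
c\,t^{1+s}e^{-\beta t^{-s}}\le\mu(y_0<t)\le C\,t^{1+s}e^{-\beta t^{-s}}.
\]
Moreover, $\E S_{0,k}^{-p}\le Ck^{-p}$ for $p\in\{s,1+s\}$ and all $k\ge1$.
\end{lemma}

\begin{proof}
Write the density of $y_0$ as $e^{-\beta g(t)}W(t)$. For the first claim it suffices to show that $c\le W\le C$ on $(0,1/4]$. Since $H(y)-g(y_0)$ is convex, $W$ is log-concave by (F1). There is $t_1\in[1/4,1/2]$ with $W(t_1)\le C$. By (F2) we have $\mu(1\le y_0\le C)\ge c$, so there is $t_2\in[1,C]$ with $W(t_2)\ge c$. The concavity of $\log W$ now gives $W\le C$ on $(0,t_1]$. It follows that $\E y_0^{-p}\le C$, and Jensen's inequality gives the second claim.

For the lower bound take $x_0=0$ and condition on all $x_j$ with $j\not\equiv1\bmod N$. The conditional density of $x_1$ on $(0,x_2)$ is proportional to $e^{-\beta g(t)-\beta U(t)}$, where $U$ is convex and
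\[
|U'(t)|\le s\sum_{j\ne0,\ j\not\equiv1}|t-x_j|^{-1-s}.
\]
By (F2), the second claim and Markov's inequality, the event
\[
1\le x_2\le C,\qquad \sum_{j\ne0,\ j\not\equiv1}|x_j|^{-1-s}\le C
\]
has probability at least $c$. On this event $|U'(t)|\le C$ for $t\le1/4$. Hence $U(t')\ge U(t)-C$ for all $t'\in(0,x_2)$, and the conditional density at $t$ is at least $ce^{-\beta g(t)}$.
\end{proof}

A gap of length $r$ displaces a number of particles of order $r$, and its cost is given by a continuum problem. For a non-decreasing function $X:\R\to\R$ we set
\[
\cI(X)\coloneqq\iint_{t<t'}b\big(X(t')-X(t),\,t'-t\big)\,dt\,dt',\qquad \nu_X\coloneqq X_*(dt)-dx,
\]
where $X_*(dt)$ is the image of Lebesgue measure. With $\hat\nu(\xi)=\int e^{-i\xi x}\nu(dx)$, the Riesz energy is
\[
\cE(\nu)\coloneqq\frac\kappa{4\pi}\int_\R|\xi|^{s-1}|\hat\nu(\xi)|^2\,d\xi,\qquad\kappa\coloneqq2\,\Gamma(1-s)\sin\frac{\pi s}2 .
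\]
It equals $\frac12\iint g(x-x')\,\nu(dx)\,\nu(dx')$ for finite signed measures for which this integral converges absolutely.

\begin{lemma}\label{lem:energy}
If $\cI(X)<\infty$, then $\nu_X$ belongs to the Sobolev space $H^{-1}(\R)$ and $\cE(\nu_X)\le\cI(X)$. Equality holds if $X(t)=t$ outside a bounded set.
\end{lemma}

\begin{proof}
For $\tau>0$ define $b^\tau$ and $\cI^\tau$ as before, with $e^{-\tau|x|}$ in place of $g(x)$, and set
\[
\cE^\tau(\nu)\coloneqq\frac1{4\pi}\int_\R\frac{2\tau}{\tau^2+\xi^2}\,|\hat\nu(\xi)|^2\,d\xi .
\]
These quantities are non-negative. Integrating $\cI^\tau$ and $\cE^\tau$ against $\tau^{s-1}d\tau/\Gamma(s)$ gives $\cI$ and $\cE$. It therefore suffices to prove the claims for fixed $\tau$. Write $w(t)=X(t)-t$.

Suppose first that $w$ is constant near $+\infty$ and near $-\infty$, and let $m=w(+\infty)-w(-\infty)$. Then $\nu_X$ has compact support and total mass $-m$. For large $T$, the image of Lebesgue measure on $[-T,T]$ is the sum of $\nu_X$ and Lebesgue measure on an interval of length $2T+m$. Hence
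\[
\lim_{T\to\infty}\iint_{-T<t<t'<T}\big(e^{-\tau(X(t')-X(t))}-e^{-\tau(t'-t)}\big)\,dt\,dt'=\frac m\tau-\frac{2m}\tau+\cE^\tau(\nu_X).
\]
The linear term of $b^\tau$ contributes
\[
\int_0^\infty\tau e^{-\tau k}\int_\R\big(w(t+k)-w(t)\big)\,dt\,dk=\frac m\tau .
\]
Thus $\cI^\tau(X)=\cE^\tau(\nu_X)$ in this case.

Now assume only that $\cI(X)<\infty$. If $|t_n|\to\infty$, then by Fatou's lemma every pointwise limit of the monotone functions $X(t_n+\cdot)-X(t_n)$ is finite and has $\cI=0$, so it is the identity. By Helly's selection theorem,
\begin{equation}\label{osc}
w(t+k)-w(t)\to0\quad\text{as }|t|\to\infty,\text{ locally uniformly in }k .
\end{equation}
In particular $|w(t')-w(t)|\le C+|t'-t|/2$ for all $t,t'$. Let $X_R$ agree with $X$ on $[-R,R]$ and have slope one on $(-\infty,-R]$ and on $[R,\infty)$. The integrand of $\cI^\tau(X_R)$ is at most $Ce^{-\tau(t'-t)/2}$, with $C$ depending on $X$ and $\tau$ only. Outside $[-R,R]^2$ it vanishes unless $R$ or $-R$ lies between $t$ and $t'$. By \eqref{osc} and dominated convergence, such pairs contribute $o(1)$ as $R\to\infty$. Therefore
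\[
\limsup_{R\to\infty}\cE^\tau(\nu_{X_R})=\limsup_{R\to\infty}\cI^\tau(X_R)\le\cI^\tau(X).
\]
Since $\nu_{X_R}\to\nu_X$ as distributions, the claim follows from weak lower semicontinuity in $H^{-1}(\R)$.
\end{proof}

The minimisation of $\cE$ in the presence of a hole is a classical balayage problem. We need the following form of its solution.

\begin{lemma}\label{lem:variational}
\begin{enumerate}
\item[(i)] Let $m\in\{1,2\}$. If the range of $X$ avoids $m$ disjoint open intervals of length one, then $\cI(X)\ge mc_s$.
\item[(ii)] For each $\varepsilon>0$ there is an increasing function $Y$ with $\cI(Y)\le c_s+\varepsilon$ that equals the identity outside a bounded set, is bi-Lipschitz on $(-\infty,0]$ and on $(0,\infty)$, and satisfies $Y(0+)-Y(0)=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Set $\alpha=1-s$ and $O=(-\frac12,\frac12)$. Let $|D|^\alpha$ be the Fourier multiplier $|\xi|^\alpha$, and let
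\[
\mathcal D(\varphi)\coloneqq\frac1{2\pi}\int|\xi|^\alpha|\hat\varphi(\xi)|^2d\xi=C_\alpha\iint\frac{(\varphi(x)-\varphi(x'))^2}{|x-x'|^{1+\alpha}}\,dx\,dx' .
\]
By Getoor's formula \cite{Getoor}, the function $\varphi_*(x)=(\frac14-x^2)_+^{\alpha/2}/\Gamma(1+\alpha)$ satisfies $|D|^\alpha\varphi_*=1$ on $O$. Its Fourier transform is $\mathcal O(|\xi|^{-1-\alpha/2})$. By dilation and mollification, $\varphi_*$ is a limit of functions in $C_c^\infty(O)$, both in $L^1$ and with respect to $\mathcal D$. Hence
\[
\mathcal D(\varphi_*)=\int\varphi_*=\frac{\Gamma(1+\alpha/2)^2}{\Gamma(1+\alpha)\,\Gamma(2+\alpha)}=\frac{2c_s}\kappa .
\]

(i) We may assume $\cI(X)<\infty$. If $\varphi$ is smooth and compactly supported in the avoided intervals, then $\int\varphi\,d\nu_X=-\int\varphi$. Lemma \ref{lem:energy} and the Cauchy--Schwarz inequality give
\[
\cI(X)\ge\cE(\nu_X)\ge\frac\kappa2\,\frac{(\int\varphi)^2}{\mathcal D(\varphi)} .
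\]
By approximation we may take for $\varphi$ the sum of $m$ translates of $\varphi_*$. They are non-negative and their product vanishes, so the cross term in $\mathcal D(\varphi)$ is non-positive. Thus $\mathcal D(\varphi)\le m\mathcal D(\varphi_*)$, and (i) follows.

(ii) Let $\nu_*=-|D|^\alpha\varphi_*$, so that $\cE(\nu_*)=\frac\kappa2\mathcal D(\varphi_*)=c_s$. Outside $\overline O$ this distribution is the positive even function
\[
\rho_*(x)=2C_\alpha\int\varphi_*(x')\,|x-x'|^{-1-\alpha}dx',
\]
which is $\mathcal O((|x|-\frac12)^{-\alpha/2})$ near $\pm\frac12$ and $\mathcal O(|x|^{-1-\alpha})$ at infinity. We extend $\rho_*$ by zero. The difference of $\nu_*$ and $\rho_*-1_O$ is supported at two points, and its Fourier transform tends to zero. Hence $\nu_*=\rho_*-1_O$, and $\int\rho_*=1$ because $\hat\nu_*(0)=0$.

Let $\rho$ be the restriction of $\rho_*$ to $\{\frac12+\frac1n\le|x|\le n\}$, normalised to have integral one. The double integral defining the energy of $\nu_*$ converges absolutely, so $\cE(\rho-1_O)\le c_s+\varepsilon$ for large $n$ by dominated convergence. Let $Y$ be the left-continuous inverse of $x\mapsto\int_0^x(1-1_O+\rho)$. Then $\nu_Y=\rho-1_O$, and $Y$ has the required properties by Lemma \ref{lem:energy}.
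\end{proof}

\begin{theorem}\label{thm:large}
Let $N\to\infty$, $r\to\infty$ and $r/N\to0$. Then, uniformly in $j\in\Z_N\setminus\{0\}$ and $t>0$,
\begin{align}
\log\mu(y_0>r)&=-(\beta c_s+o(1))\,r^{2-s},\label{one}\\
\log\mu(y_0>r,\ y_j>r)&\le-(2\beta c_s+o(1))\,r^{2-s},\label{LL}\\
\log\mu(y_0>r,\ y_j<t)&\le-(\beta c_s+o(1))\,r^{2-s}-\beta t^{-s},\label{LS}\\
\log\mu(y_0<t,\ y_j<t)&\le-2\beta t^{-s}+C.\label{SS}
\end{align}
\end{theorem}

\begin{proof}
\underline{Upper bounds}: We argue along an arbitrary sequence $j=j(N)$ with $0<|j|\le N/2$. For a gap vector $y$ and $l\in\{0,j\}$ set
\[
X^{l}_y(v)\coloneqq\frac{x_{l+\lfloor rv\rfloor}-x_l}r,\qquad v\in\R .
\]
By Lemmas \ref{lem:LLN} and \ref{lem:small} there are sets $G_N$ with $\mu(G_N)\ge1/2$ such that $z_0,z_j\ge c$ for $z\in G_N$, and such that $X^0_z$ and $X^j_z$ converge to the identity locally uniformly, uniformly in $z\in G_N$. We apply \eqref{PL} with $G=G_N$. Taking $\lambda=1/2$ and keeping the terms $(i,k)=(0,1)$ and $(j,1)$, we obtain \eqref{SS} from \eqref{d_small}.

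For the other bounds we take $\lambda=1/r$. The first term in \eqref{PL} is then $\mathcal O(r)=o(r^{2-s})$. Consider any sequences $z\in G_N$ and $y$, where either $y_0>r$ and $m=1$, or $y_0,y_j>r$ and $m=2$. We claim that
\begin{equation}\label{claim}
\liminf_{N\to\infty}\ r^{s-2}\sum_{i\in\Z_N}\sum_{k\ge2}d_{1/r}\big(S_{i,k}(y),S_{i,k}(z)\big)\ge mc_s .
\end{equation}
This implies the upper bound in \eqref{one} and \eqref{LL}. Adding the term $(j,1)$ and using \eqref{d_small}, it also implies \eqref{LS}.

To prove \eqref{claim}, pass to a subsequence that realises the lower limit, along which $j/r$ converges in $[-\infty,\infty]$ and each $X^l_y$ converges pointwise to a non-decreasing function $X^l$ with values in $[-\infty,\infty]$. Fix $R$, $\delta>0$ and $\lambda'\in(0,1)$. Since $r=o(N)$, homogeneity shows that for large $N$ the terms with $|i-l|,|i+k-l|\le Rr+1$ contribute at least
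\[
\iint_{\substack{-R<v<v'<R\\ v'-v>\delta}}d_{\lambda'}\big(X^l_y(v')-X^l_y(v),\ X^l_z(v')-X^l_z(v)\big)\,dv\,dv'
\]
to the expression in \eqref{claim}. We apply Fatou's lemma and then let $\lambda'\to0$, $\delta\to0$ and $R\to\infty$. If $X^l$ takes an infinite value, the pairs $v<0<v'$ show that the lower limit is infinite. Otherwise we obtain the lower bound $\cI(X^l)$.

The function $X^0$ has a jump of size at least one at the origin. For $m=1$ the claim therefore follows from Lemma \ref{lem:variational}~(i). Let $m=2$. If $j/r$ has a finite limit, then $X^0$ has two jumps of size at least one, or one jump of size at least two, and the same lemma applies. If $|j|/r\to\infty$, the terms used for $l=0$ and for $l=j$ are distinct for large $N$. We then obtain the lower bound $\cI(X^0)+\cI(X^j)\ge2c_s$.

\smallskip
\underline{Lower bound in \eqref{one}}: Let $Y$ be as in Lemma \ref{lem:variational}~(ii), with $Y(v)=v$ for $|v|\ge R$. Set $\Phi(x)=rY(x/r)$ for $|x|\le N/2$ and extend by $\Phi(x+N)=\Phi(x)+N$. Taking $x_0=0$, we define an injective map $y\mapsto y'$ by
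\[
y_i'=\Phi(x_{i+1})-\Phi(x_i).
\]
Its image is contained in $\{y_0'>r\}$, and its Jacobian is $J=\prod_{i=1}^{N-1}\Phi'(x_i)$. Hence
\begin{equation}\label{change}
\mu(y_0>r)\ge\E\big(J\,e^{-\beta(H(y')-H(y))}\big).
\end{equation}
By Lemma \ref{lem:LLN}, with probability tending to one only particles with $|i|\le2Rr$ modulo $N$ are moved. On this event $\log J\ge-Cr$. The linear terms of $b$ cancel for each $k$, so
\[
H(y')-H(y)=\sum_{k\ge1}\sum_{i\in\Z_N}\big(g(S_{i,k}(y'))-g(S_{i,k}(y))\big).
\]
On the same event, the non-zero terms for each $k$ lie in a deterministic set of at most $Cr$ indices $i$. Since $S_{i,k}(y')\ge cS_{i,k}(y)$ and $|S_{i,k}(y')-S_{i,k}(y)|\le Cr$, each term is bounded in absolute value by $C\min(S_{i,k}(y)^{-s},\,rS_{i,k}(y)^{-1-s})$. By Lemma \ref{lem:small}, those with $k\le\delta r$ or $k\ge r/\delta$ have total expected absolute value at most $C(\delta^{1-s}+\delta^s)r^{2-s}$. The remaining terms form a Riemann sum, by Lemma \ref{lem:LLN}. Letting $\delta\to0$ we find that, in probability,
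\[
r^{s-2}\big(H(y')-H(y)\big)\longrightarrow\iint_{v<v'}\big(g(Y(v')-Y(v))-g(v'-v)\big)\,dv\,dv' .
\]
The function $Y(v)-v$ has compact support and bounded variation. Hence the linear term in $\cI(Y)$ is absolutely integrable and has integral zero. The limit above is thus $\cI(Y)\le c_s+\varepsilon$, and \eqref{change} completes the proof.
\end{proof}

Parts (i) and (ii) of the Main Theorem follow from \eqref{one} and Lemma \ref{lem:small}. For part (iii) we record two consequences.

\begin{corollary}\label{cor:tails}
\begin{enumerate}
\item[(i)] For every $u\in\R$ we have $N\mu(u^\pm(y_0)>u)\to e^{-u}$.
\item[(ii)] Fix $L>0$ and let $E_i\coloneqq\{u^+(y_i)>-L\}\cup\{u^-(y_i)>-L\}$. Then
\[
\max_{i\ne j}\mu(E_i\cap E_j)\le N^{-2+o(1)}.
\]
\end{enumerate}
\end{corollary}

\begin{proof}
By (F1), the functions
\[
\theta_N^+(a)=-\frac{\log\mu(y_0>ar_N)}{\log N},\qquad\theta_N^-(a)=-\frac{\log\mu(y_0<at_N)}{\log N}
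\]
are convex. They equal one at $a=1$, and they converge pointwise to $a^{2-s}$ and $a^{-s}$ by \eqref{one} and Lemma \ref{lem:small}. By convexity, for every sequence $a_N\to1$ with $a_N\neq1$ the quotients $(\theta_N^\pm(a_N)-1)/(a_N-1)$ converge to $2-s$ and $-s$ respectively. This is (i). Part (ii) follows from \eqref{LL}, \eqref{LS} and \eqref{SS} with $r\sim r_N$ and $t\sim t_N$.
\end{proof}

\section{The Main Estimate}\label{sec:estimate}

The Hessian \eqref{hessian} is unbounded at small gaps and degenerates at large ones. We first replace $H$ by a function without these defects. Set
\[
M\coloneqq(\log N)^{2/s},\qquad\Lambda\coloneqq M^2\log N,\qquad I_k\coloneqq[k/M,\,Mk]\cap[k-\Lambda k^{s/2},\,k+\Lambda k^{s/2}].
\]

\begin{definition}
Let $\tilde b_k\in C^2(\R)$ agree with $b(\cdot,k)$ on $I_k$ and have constant second derivative on each component of $\R\setminus I_k$. Let $\tilde\mu$ be the probability measure on the whole hyperplane $\Pi$ with density proportional to $e^{-\beta\tilde H}$, where
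\[
\tilde H(y)\coloneqq\sum_{i\in\Z_N}\sum_{k\ge1}\tilde b_k(S_{i,k}(y)).
\]
\end{definition}

For all $a\in\R$ we have
\begin{equation}\label{btilde}
\tilde b_k''(a)\ge M^{-2-s}g''(k),\qquad|\tilde b_k''(a)-g''(k)|\le CM^{3+s}\Lambda\,k^{-3-s/2}.
\end{equation}
Let $A\coloneqq\nabla^2H(\mathbf 1)$, an operator on the vectors with sum zero. By \eqref{hessian} it is the Fourier multiplier
\[
\frac{\sigma(\xi)}{\sin^2(\xi/2)},\qquad\sigma(\xi)\coloneqq\sum_{k\ge1}g''(k)\sin^2(k\xi/2),
\]
at the non-zero frequencies $\xi\in\frac{2\pi}N\Z\cap(-\pi,\pi]$. Splitting the sum at $k=1/|\xi|$ gives $c|\xi|^{1+s}\le\sigma(\xi)\le C|\xi|^{1+s}$ and $|\sigma'(\xi)|\le C|\xi|^s$ on $[-\pi,\pi]$. Hence the $2\pi$-periodic function $q(\xi)\coloneqq\sin^2(\xi/2)/\sigma(\xi)$, with $q(0)\coloneqq0$, satisfies $|q'(\xi)|\le C|\xi|^{-s}$ there, and so
\begin{equation}\label{holder}
|q(\xi)-q(\xi')|\le C|\xi-\xi'|^{1-s}.
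\end{equation}
In particular $q(\xi)\le C|\xi|^{1-s}$ and $A\ge c$.

The next lemma is a version of the rigidity estimate of \cite{Bou1}. We include a proof because we need it for both measures.

\begin{lemma}\label{lem:rigid}
The set $\cG\coloneqq\{y\in\Pi:S_{i,k}(y)\in I_k\text{ for all }i,k\}$ satisfies $\mu(\cG^c)+\tilde\mu(\cG^c)\le N^{-10}$. Consequently $|\mu(E)-\tilde\mu(E)|\le N^{-10}$ for every Borel set $E$.
\end{lemma}

\begin{proof}
Let $\pi$ be either measure. It is log-concave and shift invariant, so $y_0$ has mean one. The lower bound in \eqref{b_lower} also holds for $\tilde b_1$, by convexity. Lemma \ref{lem:convex}~(i) therefore gives $\int|y_0|\,d\pi\le C$, and (F2) gives
\[
\pi(y_0>M)\le Ce^{-cM},\qquad\pi(1\le y_0\le C)\ge c .
\]
Next apply Lemma \ref{lem:convex}~(ii) with $\lambda=1/2$, $E=\{y_0<1/M\}$ and $G=\{1\le z_0\le C\}$, keeping only the term $(i,k)=(0,1)$. By convexity this term is non-increasing in $y_0$ for $y_0\le z_0$. Since $I_1=[1/M,M]$, its value at $y_0=1/M$ is bounded from below by \eqref{d_small}, and we obtain $\pi(y_0<1/M)\le Ce^{-\beta M^s}$. Thus the convex set $Q=\Pi\cap[1/M,M]^{\Z_N}$ satisfies $\pi(Q^c)\le CNe^{-c\log^2N}$.

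On $Q$ the Hessians of $H$ and of $\tilde H$ are at least $M^{-2-s}A$. Conditionally on $Q$, the mean of $S_{i,k}$ is $k$ by shift invariance. If $k\le N$ and $v$ is the projection of the indicator of $k$ consecutive indices onto the vectors with sum zero, then
\[
\langle v,A^{-1}v\rangle\le\frac CN\sum_{\xi\ne0}\min(k,|\xi|^{-1})^2\,|\xi|^{1-s}\le Ck^s .
\]
Hence (F3) gives $\pi(|S_{i,k}-k|>\Lambda k^{s/2}\mid Q)\le2e^{-c\log^2N}$. As $S_{i,k}-k$ is $N$-periodic in $k$, a union bound over $N^2$ pairs $(i,k)$ proves the first claim. The second follows because $\mu(\,\cdot\mid\cG)=\tilde\mu(\,\cdot\mid\cG)$.
\end{proof}

For a function $F$ on $\R^{\Z_N}$ we write $\|\nabla F\|^2\coloneqq\int\sum_i(\partial_iF)^2\,d\tilde\mu$.

\begin{theorem}[Main Estimate]\label{thm:cov}
Let $\gamma\coloneqq\min(s,1-s)/4$, and let $J,J'\subset\Z_N$ be sets at cyclic distance at least $N^{1-\gamma}$. Let $F$ and $G$ be Lipschitz $C^1$ functions of $(y_i)_{i\in J}$ and $(y_i)_{i\in J'}$ respectively. Then, for $N\ge N_0(s,\beta)$,
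\[
|\Cov_{\tilde\mu}(F,G)|\le N^{-\gamma}\,\|\nabla F\|\,\|\nabla G\| .
\]
\end{theorem}

\begin{proof}
We use the Helffer--Sj\"ostrand formula \cite{HS,NS}. Let $e^{-V}$ be a probability density on a Euclidean space whose Hessian $\nabla^2V$ is continuous, bounded and uniformly positive. Let $\cL=-\Delta+\nabla V\cdot\nabla$, a non-negative self-adjoint operator on $L^2(e^{-V})$ that acts on vector fields componentwise. Then
\[
\Cov(F,G)=\big\langle\nabla F,(\cL+\nabla^2V)^{-1}\nabla G\big\rangle_{L^2(e^{-V})} .
\]
By \eqref{btilde} this applies to $\tilde\mu$ on $\Pi$.

Let $P$ be the orthogonal projection of $\R^{\Z_N}$ onto the vectors with sum zero. Let $e_{i,k}$ be the indicator vector of the arc in $\Z_N$ that starts at $i$ and has $(k\bmod N)$ elements. Then $\nabla^2\tilde H=A+PBP$ on the range of $P$, where
\[
B(y)\coloneqq\sum_{i\in\Z_N}\sum_{k\ge1}\big(\tilde b_k''(S_{i,k}(y))-g''(k)\big)\,e_{i,k}e_{i,k}^{\mathrm T}.
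\]
On $L^2(\tilde\mu;\R^{\Z_N})$ we define
\[
\cR\coloneqq P(\cL+\beta A+\beta PBP)^{-1}P,\qquad\cR_0\coloneqq P(\cL+\beta A)^{-1}P,
\]
where the inverses are taken on the range of $P$. Thus $\Cov_{\tilde\mu}(F,G)=\langle\nabla F,\cR\nabla G\rangle$.

Set $\ell=N^{1-\gamma}$. Choose $\phi:\Z_N\to[0,1]$ equal to one on $J$ and to zero on $J'$, with first differences bounded by $C/\ell$ and second differences bounded by $C/\ell^2$. We regard $\phi$ as a diagonal matrix. Since $\phi\nabla F=\nabla F$ and $\phi\nabla G=0$,
\[
\Cov_{\tilde\mu}(F,G)=\big\langle\nabla F,[\phi,\cR]\,\nabla G\big\rangle .
\]
It remains to show that $\|[\phi,\cR]\|\le N^{-\gamma}$.

The resolvent identities give $(1+\beta\cR_0B)\cR=\cR_0$ and $(1-\beta\cR B)\cR_0=\cR$. The second implies $(1-\beta\cR B)(1+\beta\cR_0B)=1$. We take the commutator of the first with $\phi$ and multiply on the left by $1-\beta\cR B$. This yields
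\begin{equation}\label{commutator}
[\phi,\cR]=(1-\beta\cR B)\,[\phi,\cR_0]\,(1-\beta B\cR)-\beta\,\cR\,[\phi,B]\,\cR .
\end{equation}
We estimate the factors separately.

\smallskip
\underline{The operators $\cR$, $B$ and $[\phi,B]$}: By \eqref{btilde} and $A\ge c$ we have $\|\cR\|\le CM^{2+s}$. The matrix $\sum_ie_{i,k}e_{i,k}^{\mathrm T}$ has row sums at most $k^2$, and its entries vanish at cyclic distance greater than $k$ from the diagonal. Schur's test and \eqref{btilde} give, uniformly in $y$,
\begin{align*}
\|B\|&\le CM^{3+s}\Lambda\sum_{k\ge1}k^{-1-s/2}\le(\log N)^C,\\
\|[\phi,B]\|&\le CM^{3+s}\Lambda\sum_{k\ge1}k^{-1-s/2}\min(1,k/\ell)\le(\log N)^C\,\ell^{-s/2}.
\end{align*}

\underline{The operator $[\phi,\cR_0]$}: The operator $\cL$ commutes with constant matrices. By the spectral theorem it suffices to bound $[\phi,T_\lambda]$ uniformly in $\lambda\ge0$, where $T_\lambda=P(\lambda+\beta A)^{-1}P$. This matrix is the Fourier multiplier $q/(\beta+\lambda q)$ at all frequencies, including zero. The map $a\mapsto a/(\beta+\lambda a)$ is $\beta^{-1}$-Lipschitz on $[0,\infty)$. By \eqref{holder}, the commutator of $T_\lambda$ with multiplication by the character $j\mapsto e^{i\eta j}$ therefore has norm at most $C|\eta|^{1-s}$. Write $\phi(j)=\sum_\eta\hat\phi(\eta)e^{i\eta j}$ with $\eta\in\frac{2\pi}N\Z\cap(-\pi,\pi]$. The bound on the second differences gives $|\hat\phi(\eta)|\le C(\ell\eta)^{-2}$ for $\eta\neq0$. Hence
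\[
\|[\phi,\cR_0]\|\le C\ell^{-2}\sum_{\eta\ne0}|\eta|^{-1-s}\le C\ell^{-2}N^{1+s}=CN^{2\gamma-(1-s)} .
\]

We have $2\gamma-(1-s)\le-2\gamma$ and $(1-\gamma)s/2\ge7\gamma/4$. Thus \eqref{commutator} gives $\|[\phi,\cR]\|\le(\log N)^CN^{-7\gamma/4}$, which is at most $N^{-\gamma}$ for large $N$.
\end{proof}

\section{Completing the Proof of the Main Theorem}\label{sec:completing}

It remains to prove part (iii) of Theorem \ref{MAIN}. We use the classical decomposition into blocks (see \cite{LLR}). Let $f^\pm(\vartheta,u)\ge0$ be smooth functions on $\R/\Z\times\R$ that vanish for $u\le-L$ and do not depend on $u$ for $u\ge L$. Laplace functionals of such functions determine convergence in distribution. Hence we have to show that
\begin{equation}\label{laplace}
\E\exp\Big(-\int f^+d\chi_N^+-\int f^-d\chi_N^-\Big)\longrightarrow e^{-m},\qquad m\coloneqq\sum_\pm\iint\big(1-e^{-f^\pm(\vartheta,u)}\big)e^{-u}\,du\,d\vartheta .
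\end{equation}

We condition on $\vartheta_0=x_0/N$, which is independent of $y$. Let $E_i$ be the events of Corollary \ref{cor:tails}. By that corollary and Lemma \ref{lem:rigid}, both $\pi=\mu$ and $\pi=\tilde\mu$ satisfy
\begin{equation}\label{rare}
\pi(E_i)\le C/N,\qquad\pi(E_i\cap E_j)\le N^{-2+o(1)}\quad(i\ne j).
\end{equation}
Only the indices $i$ for which $E_i$ occurs contribute to \eqref{laplace}, and their number is tight. On $\cG$ we have $|x_i/N-\vartheta_0-i/N|\le\Lambda N^{s/2-1}$. We may therefore replace $x_i/N$ by $\vartheta_0+i/N$, and then $\mu$ by $\tilde\mu$. Let $\tilde\E$ denote expectation under $\tilde\mu$, and set
\[
\psi_i\coloneqq1-\exp\Big(-\sum_\pm f^\pm\big(\vartheta_0+i/N,\,u^\pm(y_i)\big)\Big).
\]
Our task is to show that $\tilde\E\prod_i(1-\psi_i)\to e^{-m}$.

The function $\psi_i$ depends on $y_i$ only, and by part (ii) of the Main Theorem
\begin{equation}\label{psi}
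0\le\psi_i\le1_{E_i},\qquad|\partial_i\psi_i|\le(\log N)^C\,1_{E_i}.
\end{equation}
The two events whose union is $E_i$ are disjoint for large $N$. Hence Corollary \ref{cor:tails}~(i) gives $\sum_i\tilde\E\psi_i\to m$.

Let $K=\lfloor N^{\gamma/2}\rfloor$. Divide $\Z_N$ into $K$ arcs whose lengths differ by at most one, and remove the last $\lceil N^{1-\gamma}\rceil$ indices from each. Call the remaining arcs $J_1,\ldots,J_K$, and set
\[
F_l\coloneqq\prod_{i\in J_l}(1-\psi_i),\qquad m_l\coloneqq\sum_{i\in J_l}\tilde\E\psi_i .
\]
Only $o(N)$ indices have been removed. By \eqref{rare},
\[
\tilde\E\prod_{i\in\Z_N}(1-\psi_i)=\tilde\E\prod_{l=1}^KF_l+o(1),\qquad\sum_{l=1}^Km_l\to m,\qquad\max_lm_l\le\frac CK .
\]
By \eqref{rare} and \eqref{psi}, every product $F$ of distinct factors $F_l$ satisfies $\|\nabla F\|\le(\log N)^C$. We apply Theorem \ref{thm:cov} to $F_l$ and $F_{l+1}\cdots F_K$ for $l=1,\ldots,K-1$ and obtain
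\[
\Big|\tilde\E\prod_{l=1}^KF_l-\prod_{l=1}^K\tilde\E F_l\Big|\le KN^{-\gamma}(\log N)^C\longrightarrow0 .
\]
Finally, the Bonferroni inequalities and \eqref{rare} give
\[
\sum_{l=1}^K\big|\tilde\E F_l-(1-m_l)\big|\le\sum_{l=1}^K\sum_{\substack{i,j\in J_l\\ i\ne j}}\tilde\mu(E_i\cap E_j)\le\frac{N^{o(1)}}K\longrightarrow0 .
\]
Hence $\prod_l\tilde\E F_l=\prod_l(1-m_l)+o(1)\to e^{-m}$. This holds for every $\vartheta_0$, so \eqref{laplace} follows by dominated convergence. The Main Theorem is proved. \qed

\end{document}
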